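\documentclass[12pt]{amsart}
\usepackage[a4paper, hmargin=2.5cm, vmargin={3cm, 3cm}]{geometry}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The improved Liouville theorem in any dimension]{Slabs are the only obstruction to the improved Liouville theorem in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buhovsky, Logunov, Malinnikova and Sodin proved that a harmonic function bounded on a $(1-\eps)$ portion of $\Z^2$ is constant, and observed that this fails on $\Z^3$. We determine the periodic graphs, of any dimension, on which their theorem is true. It holds if and only if no non-zero harmonic function is supported between two parallel hyperplanes. In particular, it holds on the body-centered cubic lattice in every dimension, and on $\Z^3$ whenever the three coordinate directions have distinct conductances. On the other periodic graphs, including the standard $\Z^d$, it holds once the density assumption is also imposed along the subspaces that carry harmonic functions. The main step is a unique continuation estimate for arbitrary linear difference equations with constant coefficients.
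\end{abstract}
\maketitle

\section{Introduction}

Bounded harmonic functions on $\Z^d$ are constant. Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS} discovered that on $\Z^2$ boundedness is needed only on a $(1-\eps)$ portion of the lattice, with no assumption on the remaining values. Bou-Rabee, Cooperman and Ganguly \cite{BCG} extended this to all periodic planar graphs.

The phenomenon has been regarded as a planar one. The proof in \cite{BCG} rests on the Jordan curve theorem, and the same paper gives a non-planar counterexample in dimension two. On $\Z^3$ there is the following counterexample \cite[Remark 1.3]{BLMS}:
\begin{equation}\label{eq:ex}
u(x)=(-1)^{x_1}\gamma^{x_3}\mathbf 1_{\{x_1=x_2\}},\qquad \gamma+\gamma^{-1}=6 .
\end{equation}

We show that neither planarity nor dimension two is necessary. Functions like \eqref{eq:ex}, supported near a hyperplane, are the only obstruction on any periodic graph, and whether they exist can be read off from one polynomial.

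\subsection{Main results}
A \emph{periodic network} of dimension $d$ is a connected locally finite graph with vertex set $\Z^d\times\{1,\dots,\nu\}$ and positive conductances $c(v,w)=c(w,v)$ on the edges, such that the graph and the conductances are invariant under translations by $\Z^d$. A real function $u$ on the vertices is \emph{harmonic} if
\[
\sum_{w\sim v}c(v,w)\bigl(u(w)-u(v)\bigr)=0\quad\text{for every vertex } v.
\]
We also view $u$ as a map from $\Z^d$ to $\R^\nu$, and $|u(x)|$ stands for the largest modulus of its components at $x$.

Let $Q_R=[-R,R]^d\cap\Z^d$ and $Q_R(y)=y+Q_R$. The letter $N$ always denotes a positive integer. As in \cite{BLMS}, $|u|$ is \emph{bounded by $1$ on a $(1-\eps)$ portion} of the network if $|Q_N\cap\{|u|>1\}|\le\eps|Q_N|$ for all sufficiently large $N$.

\begin{theorem}\label{th:main}
For a periodic network of any dimension the following are equivalent.
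\begin{itemize}
\item[(i)] There is $\eps>0$ such that every harmonic function $u$ with $|u|$ bounded by $1$ on a $(1-\eps)$ portion of the network is constant.
\item[(ii)] No non-zero harmonic function is supported between two parallel hyperplanes.
\end{itemize}
\end{theorem}

We call (i) the \emph{improved Liouville property}. Theorem \ref{th:main} is a consequence of a statement that holds on every periodic network, with or without this property. Call a linear subspace of $\R^d$ \emph{rational} if it is spanned by integer vectors.

\begin{definition}\label{def:carrier}
A rational subspace $F$ is a \emph{carrier} if some non-zero harmonic function is supported within a bounded distance from $F$. A set $S\subset\Z^d$ is \emph{$\eps$-thin in $Q_N$} if
\[
|S\cap Q_N\cap(y+F)|\le \eps N^{\dim F}\qquad\text{for every carrier $F$ and every $y\in\Z^d$.}
\]
\end{definition}

The whole space $\R^d$ is a carrier, and so is any rational subspace that contains a carrier.

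\begin{theorem}\label{th:all}
For every periodic network there is $\eps>0$ with the following property. If $u$ is harmonic and the set $\{|u|>1\}$ is $\eps$-thin in $Q_N$ for all sufficiently large $N$, then $u$ is constant.
\end{theorem}

No proper carrier $F$ that is minimal under inclusion can be left out of the hypothesis. Indeed, the support of a harmonic function living near $F$ has only $o(N^{\dim F'})$ points in $Q_N\cap(y+F')$, uniformly in $y$, for each of the other carriers $F'$.

\subsection{An algebraic test and examples}
A Laurent polynomial $P(z)=\sum_a p_az^a$ in $d$ variables, with complex coefficients, defines the operator
\[
P(T)u(x)=\sum_a p_a\,u(x+a).
\]
Carriers and thin sets for $P$ are given by Definition \ref{def:carrier}, with complex solutions of $P(T)u=0$ on $\Z^d$ in place of harmonic functions. Given a rational subspace $F$, group the terms of $P$ according to the coset $a+F$ of the exponent. We call the resulting partial sums the \emph{$F$-blocks} of $P$. Only finitely many different groupings occur.

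The Laplacian of a periodic network has the form $\Delta(T)$, where $\Delta(z)$ is a $\nu\times\nu$ matrix of Laurent polynomials. Write $\C^*=\C\setminus\{0\}$.

\begin{lemma}\label{l:test}
{\rm (a)} A rational subspace $F$ is a carrier of $P\ne0$ if and only if the $F$-blocks of $P$ have a common zero in $(\C^*)^d$.

{\rm (b)} For a periodic network, $P=\det\Delta$ has at least two terms, and each component of a harmonic function solves $P(T)u=0$. The network and $P$ have the same carriers.
\end{lemma}

In particular, for $n\in\Z^d\setminus\{0\}$ the hyperplane $n\cdot x=0$ is a carrier exactly when there is $z\in(\C^*)^d$ such that
\begin{equation}\label{eq:coset}
P(z_1t^{n_1},\dots,z_dt^{n_d})=0\qquad\text{for all } t\in\C^*.
\end{equation}
So the improved Liouville property holds if and only if the complex Fermi variety $\{\det\Delta=0\}$ contains no translate of a one-dimensional subtorus. Here is what this gives for some familiar graphs.

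\begin{corollary}\label{cor:ex}
{\rm (a)} The improved Liouville property holds, in every dimension, on the body-centered cubic lattice, that is, for the simple random walk with steps $(\pm1,\dots,\pm1)$.

{\rm (b)} Give conductance $c_i$ to the nearest-neighbor edges of $\Z^d$ parallel to the $i$-th axis. For $d=3$ the property holds if and only if $c_1,c_2,c_3$ are pairwise distinct. For $d\ge4$ it never holds.

{\rm (c)} On every Cayley graph of $\Z^2$ or $\Z^3$ with a finite generating set, the property holds for almost every choice of translation-invariant conductances.
\end{corollary}

For $d=2$ the graph in (a) is the square lattice, so (a) extends the theorem of \cite{BLMS} to all dimensions. On the standard $\Z^3$, Theorem \ref{th:all} takes the following form.

\begin{corollary}\label{cor:z3}
There is $\eps>0$ such that the following holds. Let $u$ be harmonic on the standard lattice $\Z^3$. Suppose that for all large $N$ the set $Q_N\cap\{|u|>1\}$ has at most $\eps N^3$ points, of which at most $\eps N^2$ lie on any one plane $x_i\pm x_j={\rm const}$, $i\ne j$. Then $u$ is constant.
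\end{corollary}

Lemma \ref{l:test} and the two corollaries are proved in the Appendix.

\subsection{Two theorems}
We keep the scheme of \cite{BLMS}, in which an upper bound for the growth of $u$ is played against a lower bound. The upper bound is the main new result. It uses no ellipticity, symmetry or maximum principle.

\begin{theorem*}[{\bf A}]
Let $P$ be a Laurent polynomial with at least two terms and with exponents in $Q_\rho$. There are $\eps_0,\kappa>0$ such that the following holds for all $0<\eps\le\eps_0$ and all $N$. If $u:Q_N\to\C$ satisfies $P(T)u=0$ on $Q_{N-\rho}$ and the set $\{|u|>1\}$ is $\eps$-thin in $Q_N$, then
\[
\max_{Q_{N/2}}|u|\le \exp(\eps^\kappa N).
\]
\end{theorem*}

\begin{theorem*}[{\bf B}]
For every periodic network there are $\eps,b>0$ such that the following holds. If $u$ is a non-constant harmonic function and $|u|$ is bounded by $1$ on a $(1-\eps)$ portion of the network, then
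\[
\max_{Q_N}|u|\ge e^{bN}\qquad\text{for infinitely many } N.
\]
\end{theorem*}

\begin{remark}
Applying Theorem (A) to large multiples of $u$ gives a uniqueness theorem. If $P(T)u=0$ and $u(0)\ne0$, then in each cube $Q_N$ the support of $u$ has more than $\eps_0N^{\dim F}$ points on a translate of some carrier $F$. In particular, either the equation has a non-zero solution supported on a hyperplane, or the support of every non-zero solution has positive lower density. By taking determinants, Theorem (A) also applies to periodic Schr\"odinger operators, at any energy for which the determinant is not identically zero.
\end{remark}

\subsection{Theorems \ref{th:main} and \ref{th:all} follow from Theorems (A) and (B)}
Let $u$ be as in Theorem \ref{th:all}, with $\eps$ small. By Lemma \ref{l:test}(b) we may apply Theorem (A) to each component of $u$, and we get $\max_{Q_N}|u|\le\exp(2\eps^\kappa N)$ for large $N$. Since $\R^d$ is a carrier, $|u|$ is bounded by $1$ on a $(1-\eps)$ portion of the network. If $2\eps^\kappa<b$, then Theorem (B) forces $u$ to be constant.

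Under condition (ii) of Theorem \ref{th:main} the only carrier is $\R^d$, so Theorem \ref{th:all} gives (i) with $3^{-d}\eps$ in place of $\eps$. Conversely, a harmonic function supported in a slab vanishes on a $(1-\eps)$ portion of the network for every $\eps>0$. By (i) it is constant, hence zero.

\begin{remark}[Earlier work]
Bounds of type (A) with an exceptional set of positive density were proved in dimension two: in \cite{BLMS} and \cite{BCG}, and by Li and Zhang \cite{LZ} for a three-term equation on the triangular lattice. The ideas of \cite{BLMS} entered the theory of Anderson--Bernoulli localization through \cite{DS,LZ}.

In higher dimensions, deterministic lower bounds for the support, or for the number of large values, are known for particular operators that do have lower-dimensional solutions. See \cite{LZ,LSZ} for Schr\"odinger operators with arbitrary bounded potentials, which are outside our scope, \cite{L,LSZ} for the simplex equation, and \cite{W} for the standard Laplacian. Bou-Rabee \cite{B} proved that stationary random harmonic functions on $\Z^d$ are constant. To our knowledge, the improved Liouville property was not known for any graph of dimension $d\ge3$.

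The closest work in method is that of Wang \cite{W}. In proving a sharp support bound on $\Z^3$ and bounds for the Zariski dimension of supports, he uses that a polynomial multiple of a harmonic function is polyharmonic, compares algebraic sets with their translates, and treats parallel layers by an annihilator argument. Lemmas \ref{l:mult}, \ref{l:interp} and \ref{l:flat} are related to these three ideas. Our main new tool is Proposition \ref{pr:erase}, a quantitative interpolation statement for arbitrary sets of small density. Theorem (B) needs no new idea. Its proof adapts \cite{BLMS} and the appendix of \cite{BCG}, which in turn draws on \cite{AKS}.
\end{remark}

The proof uses the commutativity of translations in an essential way. We do not know what replaces Theorem \ref{th:main} on other groups of polynomial growth.

\section{Lower bound}

In this section $u$ is harmonic on a fixed periodic network, and constants $C$ depend only on the network. We put $D_iu(x)=u(x+e_i)-u(x)$, which is again harmonic, and $M(N)=\max\{1,\max_{Q_N}|u|\}$.

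\subsection{Differences of high order}

\begin{lemma}\label{l:cacc}
For $1\le m\le N$ we have $\max_{Q_{2N}}|D_i^mu|\le (Cm/N)^mN^dM(3N)$.
\end{lemma}

\begin{proof}
It is enough to show that
\begin{equation}\label{eq:cacc}
\|D_iu\|_{\ell^2(Q_R)}\le \frac Cr\,\|u\|_{\ell^2(Q_{R+r})},\qquad R,r\ge1,
\end{equation}
and to iterate this $m$ times with $r=N/m$. For bounded $r$ the inequality is trivial. For large $r$, take a $(3/r)$-Lipschitz function $\varphi$ of $x\in\Z^d$ that equals $1$ on $Q_{R+r/3}$ and $0$ outside $Q_{R+2r/3}$. Testing the equation against $\varphi^2u$ gives
\[
\sum_{v\sim w}c(v,w)\bigl(\varphi(v)u(v)-\varphi(w)u(w)\bigr)^2=\sum_{v\sim w}c(v,w)u(v)u(w)\bigl(\varphi(v)-\varphi(w)\bigr)^2 .
\]
The right side is at most $Cr^{-2}\|u\|^2_{\ell^2(Q_{R+r})}$. Each vertex is joined to its translate by $e_i$ by a path of bounded length, so the left side is at least $C^{-1}\|D_iu\|^2_{\ell^2(Q_R)}$.
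\end{proof}

\subsection{Propagation of smallness}

\begin{lemma}\label{l:1d}
Let $f:\Z\to\R$, and let $J$ be a set of $l$ consecutive integers such that $|f|\le A$ on at least half of $J$. Then for $1\le m\le l/2$,
\[
\max_J|f|\le(8e)^mA+\frac{l^m}{m!}\max_J|D^mf|.
\]
\end{lemma}

\begin{proof}
Let $s=\lfloor l/(2m)\rfloor\ge l/(4m)$. Taking every $s$-th point of $J\cap\{|f|\le A\}$, we get nodes $x_1<\dots<x_m$ with $|x_i-x_j|\ge s|i-j|$. The Lagrange polynomial of $f$ with these nodes is bounded on $J$ by
\[
A\Bigl(\frac ls\Bigr)^{m-1}\sum_{j=1}^m\frac1{(j-1)!\,(m-j)!}\le A\frac{(8m)^{m-1}}{(m-1)!}\le(8e)^mA .
\]
At any other point $x\in J$ the interpolation error equals $f[x_1,\dots,x_m,x]\prod_j(x-x_j)$. A divided difference of order $m$ with nodes in $J$ is a convex combination of the numbers $D^mf(y)/m!$, $y\in J$. This follows by inserting the missing integers $\xi$ one at a time, using
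\[
(y_m-y_0)f[y_0,\dots,y_m]=(\xi-y_0)f[y_0,\dots,y_{m-1},\xi]+(y_m-\xi)f[\xi,y_1,\dots,y_m].\qedhere
\]
\end{proof}

\begin{prop}\label{pr:prop}
Let $0<\theta<1$ and $\eps<(\theta/10)^d$, and let $|u|$ be bounded by $1$ on a $(1-\eps)$ portion of the network. Then for all large $N$ and $1\le m\le\theta N/2$,
\begin{equation}\label{eq:prop}
M(N)\le C^m\Bigl(1+\frac{(\theta N)^m}{m!}\max_i\max_{Q_{2N}}|D_i^mu|\Bigr),
\end{equation}
where $C$ does not depend on $\theta$.
\end{prop}

\begin{proof}
Fix $y\in Q_N$ and let $Q=Q_{\theta N}(y)\subset Q_{2N}$. A side of $Q$ has $l$ points, with $\theta N\le l\le3\theta N$. The set $G_0=Q\cap\{|u|\le1\}$ satisfies $|Q\setminus G_0|\le\eps(5N)^d<2^{-d}|Q|$.

For $i=1,\dots,d$, let $G_i$ be the union of those rows of $Q$ parallel to $e_i$ that have at least half of their points in $G_{i-1}$. Then $|Q\setminus G_i|\le2|Q\setminus G_{i-1}|$, so $G_d$ is not empty. Membership in $G_i$ does not depend on the first $i$ coordinates, and therefore $G_d=Q$. Lemma \ref{l:1d}, applied to each component of $u$, bounds $|u|$ on $G_i$ in terms of its maximum on $G_{i-1}$. After $d$ steps we obtain \eqref{eq:prop}.
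\end{proof}

\subsection{Proof of Theorem (B)}
By Lemma \ref{l:cacc}, inequality \eqref{eq:prop} implies
\[
M(N)\le C_*^m\bigl(1+\theta^mN^dM(3N)\bigr),\qquad 1\le m\le\theta N/2,
\]
with $C_*\ge e$ independent of $\theta$. Choose $\theta=C_*^{-9}$, $\eps<(\theta/10)^d$ and $b=\theta/10$. Suppose that $M(N)\le e^{bN}$ for all large $N$. We must show that $u$ is constant.

For large $N$ the integer $m=\lceil\log(N^dM(3N))/\log(1/\theta)\rceil$ is at most $\theta N/2$. With this $m$ we get
\[
\log M(N)\le\tfrac19\log M(3N)+C\log N .
\]
Since $9^{-j}\log M(3^jN)\to0$ as $j\to\infty$, iteration gives $M(N)\le N^C$ for large $N$. Now fix $m>C+d$ and let $N\to\infty$ in Lemma \ref{l:cacc}. We find that $D_i^mu\equiv0$ for every $i$, and then \eqref{eq:prop} shows that $u$ is bounded. On each line parallel to an axis the components of $u$ are thus bounded polynomials, so $u$ is invariant under translations. It takes finitely many values, and is constant by the maximum principle.\qed

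\section{Upper bound}

We will multiply $u$ by a polynomial of small degree and moderate size that equals $1$ at a given point and vanishes on the exceptional set, except on a few hyperplanes through that point. The product solves a power of the original equation. Repeating this inside the hyperplanes, we lower the dimension of the exceptional set until it lies in a subspace that is not a carrier. There the Nullstellensatz applies.

Sections \ref{ss:interp} and \ref{ss:erase} do not involve the equation. In them polynomials are real and constants depend only on $d$. The parameter $\lambda$ is at least $2$, so that any constant can be absorbed into a power of $\lambda$.

\subsection{Interpolation on sets with few collinear points}\label{ss:interp}
The first lemma is a polynomial version of a classical fact about separated sets, which goes back to Ingham \cite{I}.

\begin{lemma}\label{l:sep}
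Let $1\le L\le N$, and let $\mu$ be a non-zero real function on $Q_N$. Suppose that the points of its support are at distance at least $L$ from each other. Then $\sum_x\mu(x)p(x)\ne0$ for some polynomial $p$ of degree at most $CN/L$.
\end{lemma}

\begin{proof}
For odd $s$, the formula $g(\sin\phi)=\sin (s\phi)/(s\sin\phi)$ defines an even polynomial $g$ of degree $s-1$, with $g(0)=1$ and $|g(t)|\le1/(s|t|)$ on $[-1,1]$. Let $|\mu|$ attain its maximum at $y$, and put
\[
p(x)=g\Bigl(\frac{\|x-y\|}{2\sqrt d\,N}\Bigr)^{d+1},
\]
where $\|\cdot\|$ is the Euclidean norm. This is a polynomial of degree less than $(d+1)s$, and $p(y)=1$. At most $C2^{jd}$ points of the support lie within distance $2^jL$ from $y$. Hence the sum of $|p|$ over the points of the support other than $y$ is at most $C(N/(sL))^{d+1}$. This is less than $1$ for a suitable odd $s\le C'N/L$.
\end{proof}

The next lemma is where the lattice structure enters.

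\begin{lemma}\label{l:interp}
There is $K_1$ such that the following holds for $\lambda\ge2$. If no line contains more than $\lambda^{-K_1}N$ points of a set $A\subset Q_N$, then every real function on $A$ is the restriction of a polynomial of degree at most $N/\lambda$.
\end{lemma}

\begin{proof}
We may assume that $A$ is not empty, and then $N\ge\lambda^{K_1}$. With the constant $C$ from Lemma \ref{l:sep}, put
\[
L=\lceil 2C\lambda\rceil,\qquad r=\frac N{2\lambda|Q_L|},\qquad t=\Bigl\lfloor\frac r{2dL}\Bigr\rfloor .
\]
If $K_1$ is large, then $L\le N$ and $t\ge c\lambda^{-d-2}N$, with $c=c(d)>0$.

\emph{Step 1.} We claim that for every non-empty $A'\subset A$ and every $a\in Q_L\setminus\{0\}$ there is a polynomial $q$ of degree at most $r$ that vanishes on $A'-a$, but not on all of $A'$.

Cover $Q_N$ by at most $(4N/t)^d$ cubes with $t^d$ lattice points each. One of them meets $A'$ in a set $X$ with $|X|\ge(t/(4N))^d|A'|$. At least $\lambda^{K_1}|X|/N$ lines parallel to $a$ meet $X$, and the set $Y=X+\{a,2a,\dots,ta\}$ has at least $t$ points on each of them. So for large $K_1$,
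\[
|Y|\ge\lambda^{K_1}\,\frac tN\Bigl(\frac t{4N}\Bigr)^d|A'|>|A'| .
\]
The set $Y$ lies in a lattice cube of side length $2Lt$. Hence every function on $Y$ is the restriction of a polynomial of degree at most $2dLt\le r$. Thus, on polynomials of degree at most $r$, restriction to $Y$ has larger rank than restriction to $A'$. It follows that one of these polynomials, say $g$, vanishes on $A'$ but not on all of $Y$.

Let $j\ge1$ be the least integer such that $g$ does not vanish on all of $A'+ja$. Then $g$ vanishes on $A'+(j-1)a$, and $q(x)=g(x+ja)$ has the required properties.

\emph{Step 2.} If the lemma fails, then some non-zero function $\mu$ on $A$ is orthogonal to all polynomials of degree at most $N/\lambda$. Apply Step 1 to its support. The function $q\mu$ is non-zero, and no two points of its support differ by $a$. Do this successively for all $a\in Q_L\setminus\{0\}$. The supports decrease, and the total degree of the multipliers is at most $N/(2\lambda)$. We end with a non-zero function that has $L$-separated support and is orthogonal to all polynomials of degree at most $N/(2\lambda)$. This contradicts Lemma \ref{l:sep}.
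\end{proof}

\subsection{Erasing a sparse set}\label{ss:erase}
We have no a priori bound for $u$ on the exceptional set. So our polynomials must vanish there exactly, and we must also control their size.

\begin{definition}
A set $A\subset Q_N$ can be \emph{erased at cost $k$} if there is a polynomial $q$ with
\[
q(0)=1,\qquad q|_A=0,\qquad \deg q\le k,\qquad \max_{Q_N}|q|\le e^k .
\]
\end{definition}

Multiplying the polynomials, we see that costs add when we take unions.

\begin{lemma}\label{l:half}
There is $K_2$ such that the following holds for $\lambda\ge2$. If no line contains more than $\lambda^{-K_2}N$ points of $A\subset Q_N\setminus\{0\}$, then some subset containing at least half of $A$ can be erased at cost $N/\lambda$.
\end{lemma}

\begin{proof}
Again we may assume $N\ge\lambda^{K_2}$. Let $k=\lfloor N/(B\lambda^2)\rfloor$, where $B$ is a large constant. Take $K_2$ so large that $k\ge1$ and Lemma \ref{l:interp} applies with $B\lambda^2$ in place of $\lambda$. For $x\in Q_N$ consider the integer vector
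\[
\omega(x)=\Bigl(\binom{x_1}{\alpha_1}\cdots\binom{x_d}{\alpha_d}\Bigr)_{\alpha_1+\dots+\alpha_d\le k}.
\]
It has at most $2^{kd}$ entries, each of modulus at most $\binom{N+k}k^d$. Therefore
\[
\|\omega(x)\|\le\Lambda:=(4eN/k)^{kd}.
\]
Note that $\Lambda\ge(4eN)^d\ge|Q_N|+1$. The entries of $\omega$ form a basis of the polynomials of degree at most $k$. By Lemma \ref{l:interp}, the vectors $\omega(x)$, $x\in A$, are linearly independent. Their Gram determinant is a positive integer, so the parallelepiped they span has volume at least $1$.

As long as one of these vectors is at distance less than $1/\Lambda$ from the span of the other remaining ones, discard it. If $j$ vectors are discarded, then $1\le\Lambda^{-j}\Lambda^{|A|-j}$. So the set $A'$ of remaining points contains at least half of $A$. The basis dual to $\{\omega(x)\}_{x\in A'}$ consists of vectors of norm at most $\Lambda$. It gives polynomials $f_x$, $x\in A'$, of degree at most $k$, such that
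\[
f_x(x)=1,\qquad f_x=0\ \text{ on }A'\setminus\{x\},\qquad \max_{Q_N}|f_x|\le\Lambda^2 .
\]
Add to them $f_0=1-\sum_{x\in A'} f_x$, which vanishes on $A'$ and is bounded by $\Lambda^3$ on $Q_N$. These polynomials sum to $1$, so one of them, $f$, satisfies $|f(0)|\ge1/\Lambda$.

If $f=f_0$, let $q=f/f(0)$. If $f=f_y$ with $y\in A'$, choose $i$ with $y_i\ne0$ and let $q(x)=(1-x_i/y_i)f(x)/f(0)$. In both cases $q(0)=1$, $q$ vanishes on $A'$, $\deg q\le k+1$, and $|q|\le\Lambda^5$ on $Q_N$. The cost is at most $Ck\log(4eN/k)\le C'\sqrt{kN}$, which does not exceed $N/\lambda$ when $B$ is large.
\end{proof}

Next we drop the assumption on lines. Let $H(h)$ be the union of the hyperplanes $n\cdot x=0$ over all $n\in Q_h\setminus\{0\}$. For $d=1$ and $h\ge1$ this is just the origin.

\begin{prop}\label{pr:erase}
There is $K_0=K_0(d)$ such that the following holds for $\lambda\ge2$ and $N\ge3$. If $S\subset Q_N$ and $|S|\le\lambda^{-K_0}N^d$, then
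\[
S\setminus H\bigl((\lambda\log N)^{K_0}\bigr)
\]
can be erased at cost $N/\lambda$.
\end{prop}

\begin{proof}
We use induction on $d$. The case $d=1$ is included in the argument.

\emph{Step 1.} We find $K_3$ with the following property. If $|S|\le\lambda^{-K_3}N^d$ and $S$ is disjoint from $H((\lambda\log N)^{K_3})$, then at least half of $S$ can be erased at cost $N/\lambda$.

Put $\tau=(2\lambda)^{-K_2}$, and call a line \emph{rich} if it contains more than $\tau N$ points of $S$. By Lemma \ref{l:half}, at least half of the points of $S$ that lie on no rich line can be erased at cost $N/(2\lambda)$. It remains to erase, at the same cost, all points on rich lines. If $d=1$ and $K_3$ is large, there are none. Let $d\ge2$.

We may assume that $S$ is not empty. Then $N\ge\lambda^{K_3/d}$, and $\tau N\ge2$ for large $K_3$. So each rich line is parallel to a vector $a\in Q_L\setminus\{0\}$, where $L=\lceil4/\tau\rceil$. Fix such an $a$, choose $j$ with $a_j\ne0$, and define
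\[
\pi_a:\R^d\to\R^{d-1},\qquad \pi_a(x)=(a_jx_i-a_ix_j)_{i\ne j}.
\]
This map is onto, and its kernel is $\R a$. It sends $Q_N$ into the $(d-1)$-dimensional lattice cube of radius $N'=2LN$. The rich lines parallel to $a$ are disjoint, so they are mapped to a set $S_a\subset\pi_a(S)$ with
\[
|S_a|\le\frac{|S|}{\tau N}\le\tau^{-1}\lambda^{-K_3}N^{d-1}.
\]

Let $\lambda'=4\lambda L|Q_L|$ and $h'=(\lambda'\log N')^{K_0(d-1)}$. The numbers $\tau^{-1}$, $L$ and $\lambda'$ are bounded by a power of $\lambda$ that does not depend on $K_3$. Hence for large $K_3$,
\[
|S_a|\le(\lambda')^{-K_0(d-1)}(N')^{d-1},\qquad \pi_a^{-1}\bigl(H(h')\bigr)\subset H(dLh')\subset H\bigl((\lambda\log N)^{K_3}\bigr).
\]
The inclusion shows that $S_a$ is disjoint from $H(h')$. By the induction hypothesis, some polynomial $q_a$ erases all of $S_a$ at cost $N'/\lambda'=N/(2\lambda|Q_L|)$. The product of the polynomials $q_a\circ\pi_a$ over all $a$ erases the points on rich lines at cost $N/(2\lambda)$.

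\emph{Step 2.} Now we iterate, paying less each time. Let $S_1=S\setminus H((\lambda\log N)^{K_0})$ and $\lambda_j=2j^2\lambda$. While $S_j$ is not empty, apply Step 1 to $S_j$ with the parameter $\lambda_j$, and let $S_{j+1}$ be the set of points that remain.

Let us check that Step 1 applies when $K_0$ is large. First,
\[
|S_j|\le2^{1-j}\lambda^{-K_0}N^d\le\lambda_j^{-K_3}N^d,
\]
because the sequence $2^{1-j}(2j^2)^{K_3}$ is bounded. Second, if $S_j$ is not empty, then $j\le1+d\log_2N$, and so $(\lambda_j\log N)^{K_3}\le(\lambda\log N)^{K_0}$. The process therefore erases all of $S_1$, at a total cost of at most $\sum_jN/\lambda_j<N/\lambda$.
\end{proof}

\subsection{Two lemmas on the equation}
Fix a non-zero Laurent polynomial $P$ with exponents in $Q_\rho$. From now on constants may depend on $P$. A function $v$ on $Q_R(y)$ is a \emph{solution of order $k$} in this cube if $P(T)^kv=0$ on $Q_{R-\rho k}(y)$. Such a function is also a solution of any higher order, and in any smaller cube.

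\begin{lemma}\label{l:mult}
If $v$ is a solution of order $k$ and $q$ is a polynomial of degree at most $j$, then $qv$ is a solution of order $k+j$ in the same cube.
\end{lemma}

\begin{proof}
It suffices to take $q=x_i$ and $j=1$. In this case
\[
P(T)^{k+1}(x_iv)=x_iP(T)^{k+1}v+(k+1)\,(z_i\partial_iP)(T)\,P(T)^kv .\qedhere
\]
\end{proof}

It is important that the constant in the next lemma does not depend on $F$.

\begin{lemma}\label{l:flat}
There is an integer $C_0=C_0(P)\ge1$ with the following property. Let $F$ be a rational subspace such that the $F$-blocks of $P$ have no common zero in $(\C^*)^d$. If $v$ is a solution of order $k\ge1$ in $Q_{C_0k}(y)$ and $|v|\le1$ outside $y+F$, then $|v(y)|\le e^{C_0k}$.
\end{lemma}

\begin{proof}
Assume $y=0$. Let $G$ be the compact group of characters of $\Z^d$ that equal $1$ on $F\cap\Z^d$. For $\chi\in G$ put $P_\chi(z)=\sum_ap_a\chi(a)z^a$. The block containing the exponent $a$ equals $\int_G\overline{\chi(a)}P_\chi\,d\chi$, where $d\chi$ is the normalized Haar measure.

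Choose a basis $P_{\chi_1},\dots,P_{\chi_s}$ of the span of all $P_\chi$ whose determinant, with respect to some fixed basis, has maximal modulus. Here $s\le|Q_\rho|$. By Cramer's rule, each $P_\chi$ is a combination of the $P_{\chi_i}$ with coefficients of modulus at most $1$. The same is then true for each block.

By the Nullstellensatz, $1$ is a combination of the blocks with Laurent polynomial coefficients. We fix one such identity for each of the finitely many possible families of blocks. This gives
\[
1=\sum_{i=1}^sB_iP_{\chi_i},
\]
where the exponents and coefficients of the $B_i$ are bounded independently of $F$. Raise this identity to the power $sk$. Each term of the expansion contains one of the $P_{\chi_i}$ at least $k$ times, so
\[
1=\sum_{i=1}^sE_iP_{\chi_i}^k .
\]
The exponents of $E_i$ lie in $Q_{Ck}$, and the sum of the moduli of its coefficients is at most $e^{Ck}$.

Since $P_\chi(T)(\overline\chi v)=\overline\chi\,P(T)v$, the function $P_{\chi_i}(T)^k(\overline{\chi_i}v)$ vanishes on $Q_{Ck}$ when $C_0\ge C+\rho$. Consequently,
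\[
v(0)=\sum_{i=1}^s\bigl[(E_iP_{\chi_i}^k)(T)\,(v-\overline{\chi_i}v)\bigr](0).
\]
The function $v-\overline{\chi_i}v$ vanishes on $F$ and is bounded by $2$ elsewhere. This proves the lemma for large $C_0$.
\end{proof}

If $z$ is a common zero of the $F$-blocks, then $z^x\mathbf 1_F(x)$ solves $P(T)u=0$. So Lemma \ref{l:flat} applies to every rational subspace that is not a carrier.

\subsection{Proof of Theorem (A)}
Let $S=Q_N\cap\{|u|>1\}$. We may assume that $S$ is not empty. As $P$ has at least two terms, it has a zero in $(\C^*)^d$, and $\R^d$ is a carrier. Thinness then gives $\eps N^d\ge1$. In particular, $N$ is as large as we wish when $\eps_0$ is small.

Let $K_0\ge1$ be an exponent for which Proposition \ref{pr:erase} holds in all dimensions up to $d$. Put
\[
K=8d^2K_0,\qquad \lambda=\eps^{-1/K},\qquad h=(2\lambda\log 2N)^{K_0}.
\]
Then $\lambda\le N^{d/K}$. For small $\eps_0$ we have $\lambda\ge2$ and
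\begin{equation}\label{eq:par}
\eps\le(2\lambda)^{-K_0},\qquad |Q_h|\log(2dNh)\le\sqrt N\le N/\lambda .
\end{equation}
Starting with $C_0$ from Lemma \ref{l:flat}, define $C_m=m(3C_{m-1}+1)+1$ for $1\le m\le d$.

\begin{claim*}
Let $0\le m\le d$, let $F$ be a rational subspace with $\dim F\le m$, and let $k\ge N/\lambda$ be an integer. Suppose that $v$ is a solution of order $k$ in $Q_{C_mk}(y)\subset Q_N$, and that $|v|\le1$ outside $S\cap(y+F)$. Then $|v(y)|\le e^{C_mk}$.
\end{claim*}

The theorem follows by taking $m=d$, $F=\R^d$, $v=u$, $k=\lceil N/\lambda\rceil$ and $y\in Q_{N/2}$. Indeed, with $\kappa=1/(2K)$ and $\eps_0$ small we have $C_dk\le\eps^\kappa N\le N/2$.

\begin{proof}[Proof of the claim]
We use induction on $m$. Lemma \ref{l:flat} covers the case when $F$ is not a carrier. It also covers $m=0$, since the blocks are then single terms. So let $F$ be a carrier of dimension $m\ge1$.

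\emph{Step 1. Reduction to a union of hyperplanes in $y+F$.} Choose a coordinate projection $\pi:\R^d\to\R^m$ that is bijective on $F$. Since $S$ is thin, the set $\pi((S-y)\cap F)$ has at most $\eps N^m$ points. It lies in the $m$-dimensional lattice cube of radius $2N$. By \eqref{eq:par}, we may apply Proposition \ref{pr:erase} to it, with $2N$ and $2\lambda$ in place of $N$ and $\lambda$. We get a polynomial $q$ that erases the part of this set outside $H(h)$ at cost $N/\lambda\le k$.

Let $\mathcal L$ be the family of affine functions $\ell(x)=n\cdot\pi(x-y)$, where $n$ runs over the non-zero integer vectors in $[-h,h]^m$. They take integer values on $\Z^d$, vanish at $y$, and are non-constant on $y+F$. By \eqref{eq:par}, the product of any subfamily of $\mathcal L$ has degree at most $k$ and is bounded by $e^k$ on $Q_N$. Put
\[
w(x)=e^{-k}q(\pi(x-y))\,v(x),\qquad E=\{x\in S\cap(y+F):\ \ell(x)=0\text{ for some }\ell\in\mathcal L\}.
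\]
By Lemma \ref{l:mult}, $w$ is a solution of order $2k$. Moreover, $|w|\le1$ outside $E$.

\emph{Step 2. Removing the union in $m$ rounds.} For $x\in E$ let $\mathcal L_x=\{\ell\in\mathcal L:\ell(x)=0\}$. The common zeros of $\mathcal L_x$ in $y+F$ form a set
\[
y+F_x=x+F_x,
\]
where $F_x$ is a rational subspace with $\dim F_x<m$. For $0\le j\le m$ put
\[
R_j=3(m-j)C_{m-1}k,\qquad M_j=\exp\bigl(j(3C_{m-1}+1)k\bigr),\qquad E_j=\{x\in E:\dim F_x<m-j\}.
\]
We show by induction on $j$ that
\begin{equation}\label{eq:round}
|w|\le M_j\quad\text{on }Q_{R_j}(y)\setminus E_j .
\end{equation}
This is true for $j=0$, because $E_0=E$. Assume it for some $j<m$. We only have to estimate $w$ at the points $x\in E\cap Q_{R_{j+1}}(y)$ with $\dim F_x=m-j-1$. Fix such an $x$, and let $g$ be the product of all $\ell\in\mathcal L\setminus\mathcal L_x$. Then $|g(x)|\ge1$.

Suppose that $x'\in E_j$ and $g(x')\ne0$. Then $\mathcal L_{x'}\subset\mathcal L_x$, so $F_{x'}\supset F_x$. Also $\dim F_{x'}\le\dim F_x$. Hence $F_{x'}=F_x$ and $x'\in S\cap(x+F_x)$. Together with \eqref{eq:round}, this shows that in the cube $Q_{3C_{m-1}k}(x)\subset Q_{R_j}(y)$ we have
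\[
|gw|\le e^kM_j\quad\text{outside }S\cap(x+F_x).
\]
The function $gw$ is a solution of order $3k$. We apply the claim for $m-1$, with the subspace $F_x$ and the order $3k$, and get
\[
|w(x)|\le|g(x)w(x)|\le e^{3C_{m-1}k}e^kM_j=M_{j+1}.
\]
This proves \eqref{eq:round} for all $j$. The set $E_m$ is empty, so $|v(y)|=e^k|w(y)|\le e^kM_m=e^{C_mk}$.
\end{proof}

This completes the proof of Theorem (A).

\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}
\renewcommand{\thesection}{\Alph{section}}

Here we verify the algebraic test and apply it to the examples.

\subsection{Proof of Lemma \ref{l:test}}
(a) We have already noted that a common zero $z$ of the blocks gives the solution $z^x\mathbf 1_F(x)$. Conversely, let $u$ be a solution supported within a bounded distance from $F$, with $u(y)\ne0$. Since $F$ is rational, the support lies in finitely many translates of $F$. Take a product $q$ of affine functions that vanishes on all of them except $y+F$, with $q(y)\neq0$. By Lemma \ref{l:mult}, $qu$ is a solution of finite order, and it is supported in $y+F$. If the blocks had no common zero, Lemma \ref{l:flat} applied to large multiples of $qu$ would give $u(y)=0$.

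(b) Constants are harmonic, so $P(1,\dots,1)=0$. If a real vector $\phi$ lies in the kernel of $\Delta(-1,\dots,-1)$, then $(-1)^{x_1+\dots+x_d}\phi$ is harmonic and takes finitely many values. By the maximum principle it is constant, so $\phi=0$. Thus $P\ne0$, and $P$ has at least two terms.

Multiplying $\Delta(T)u=0$ by the adjugate matrix shows that each component of a harmonic function solves $P(T)u=0$. Hence carriers of the network are carriers of $P$.

Now let $F$ be a carrier of $P$. Changing the basis of $\Z^d$, we may write $x=(x',x'')\in\Z^m\times\Z^{d-m}$ with $F=\{x''=0\}$. By (a), there is $\zeta\in(\C^*)^m$ such that $\det\Delta(\zeta,t)=0$ identically in $t\in(\C^*)^{d-m}$. Hence $\Delta(\zeta,t)\phi(t)=0$ for some non-zero vector of Laurent polynomials $\phi(t)=\sum_\beta\phi_\beta t^\beta$. Comparing coefficients, we see that
\[
u(x',x'')=\zeta^{x'}\phi_{-x''}
\]
satisfies $\Delta(T)u=0$. Its real or imaginary part is a non-zero harmonic function supported within a bounded distance from $F$.\qed

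\subsection{Proof of Corollaries \ref{cor:ex} and \ref{cor:z3}}
Every proper carrier lies in a rational hyperplane, which is again a carrier. By Theorems \ref{th:main} and \ref{th:all}, the improved Liouville property therefore holds exactly when no rational hyperplane is a carrier.

(a) The steps $(\pm1,\dots,\pm1)$ generate a sublattice of finite index in $\Z^d$. It does not matter whether portions are measured in the cubes of $\Z^d$ or in a basis of this sublattice, since this changes $\eps$ by a constant factor. A harmonic function, extended by zero to $\Z^d$, solves $P(T)u=0$ with
\[
P(z)=\prod_{i=1}^d(z_i+z_i^{-1})-2^d .
\]
Given $z$ and $n\ne0$, choose $i$ with $n_i\ne0$ and $t$ with $(z_it^{n_i})^2=-1$. Then the left side of \eqref{eq:coset} equals $-2^d$. So no hyperplane is a carrier.

(b) Here $P(z)=\sum_ic_i(z_i+z_i^{-1}-2)$. Let $d=3$ and suppose that \eqref{eq:coset} holds. The coefficient of $t^0$ vanishes, so one of the $n_i$ is zero, say $n_3$. The leading coefficient vanishes too, so $|n_1|=|n_2|$, and we may take $n=(1,\pm1,0)$. Then \eqref{eq:coset} reads
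\[
c_1z_1+c_2z_2^{\pm1}=0,\qquad c_1z_1^{-1}+c_2z_2^{\mp1}=0,\qquad c_3(z_3+z_3^{-1})=2(c_1+c_2+c_3).
\]
This system is solvable if and only if $c_1=c_2$. So the planes that are carriers are exactly the planes $x_i=\pm x_j$ with $i\ne j$ and $c_i=c_j$. There are no carriers of smaller dimension, since each of them would lie in infinitely many rational planes. This proves (b) for $d=3$. Together with Theorem \ref{th:all}, it also proves Corollary \ref{cor:z3}.

For $d\ge4$ take $n=(1,1,1,0,\dots,0)$. Let $z_1=1$, choose $z_2$ with $(c_1+c_2z_2)(c_1+c_2z_2^{-1})=c_3^2$, and let $z_3=-(c_1+c_2z_2)/c_3$. Then the coefficients of $t$ and $t^{-1}$ in \eqref{eq:coset} vanish. A suitable choice of $z_4,\dots,z_d$ makes the remaining coefficient vanish.

(c) Let $\Sigma=-\Sigma\subset\Z^d\setminus\{0\}$ be the generating set. Then $P(z)=\sum_{a\in\Sigma}c_a(z^a-1)$ depends on $s=|\Sigma|/2$ positive parameters $c_a=c_{-a}$. Only finitely many groupings into blocks occur. So it suffices to show that a given rational hyperplane $F$ is a carrier only for a null set of parameters. We may assume $F=\{x_d=0\}$ and look for common zeros of the blocks with $z_d=1$.

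Let $B$ be a non-empty intersection of $\Sigma$ with a coset of $F$ other than $F$. If $|B|=1$, then $F$ is not a carrier. Otherwise, the blocks corresponding to $B$, $-B$ and $F$ give, for each $z$, three linear equations for the parameters. In these equations the variables $c_a$, $a\in B$, have the coefficient vectors
\[
(z^a)_{a\in B},\qquad(z^{-a})_{a\in B},\qquad(-2,\dots,-2).
\]
If the third vector lies in the span of the first two, there is no positive solution, and we discard this $z$. For the remaining $z$ the system has rank $3$, unless the first two vectors are proportional. That happens on an algebraic set of dimension at most $d-2$, and there the rank is at least $2$.

Hence the remaining complex solutions $(z,c)$ form a constructible set of dimension at most
\[
\max\{(d-1)+(s-3),\ (d-2)+(s-2)\}=s+d-4<s .
\]
Its projection to the parameter space lies in a proper algebraic subset of $\C^s$, which meets $\R^s$ in a null set.\qed

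\end{document}
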